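\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\heat}{\mathbf{p}}
\newcommand{\lap}{\Delta}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Ric}{\operatorname{Ric}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Harmonic maps and the dispersion of heat]{Harmonic maps to negatively curved spaces and the dispersion of heat}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a coarsely Lipschitz map from a complete manifold with Ricci curvature bounded below to a pinched Hadamard manifold, and suppose that $f$ does not send arbitrarily large balls uniformly close to geodesics. We prove that $f$ is at bounded distance from a harmonic map if and only if the push-forward of the heat kernel by $f$ decays exponentially. The harmonic map is then unique. We deduce that the Schoen Conjecture holds for a Gromov hyperbolic domain of bounded geometry exactly when the domain has a spectral gap.
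\end{abstract}

\maketitle

\section{Introduction}

\subsection{The existence problem and the statements of the results}
A basic problem about harmonic maps between noncompact spaces is to decide which maps $f:X\to Y$ lie at bounded distance from a harmonic one. Schoen, and then Li and Wang \cite{l-w}, conjectured that every quasi-isometry of $\Hy^n$ does. Markovic \cite{m-1} proved this for $n=3$, by showing that the quasi-isometry constants of the harmonic extension of a $K$-quasiconformal map of $\Sp^2$ depend only on $K$. The other dimensions were settled by Markovic \cite{m-2} and by Lemm and Markovic \cite{l-m}.

Much more is known today. Benoist and Hulin treated quasi-isometric embeddings between rank one symmetric spaces \cite{b-h-1}, coarse embeddings between pinched Hadamard manifolds \cite{b-h-2}, and certain quotients of such manifolds \cite{b-h-3}. Sidler and Wenger \cite{s-w} treated quasi-isometric embeddings of pinched Hadamard manifolds into proper Gromov hyperbolic $\CAT(0)$ spaces. Some maps that are not embeddings were handled by Pankka and Souto \cite{p-s} and by To\v{s}i\'c \cite{tosic}. In all these works the domain is negatively curved.

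The work closest to this paper is that of Riestenberg and Smillie \cite{r-s}. They pose the problem for coarsely Lipschitz maps from a manifold with Ricci curvature bounded below to a proper $\CAT(0)$ space, and they give a sufficient condition called stability: for some $t$, the heat semigroup at time $t$ raises every function $d(f(\cdot),y)$ by at least $1$. They verify it for several classes of maps to symmetric spaces, also of higher rank.

We give a necessary and sufficient condition when the target has pinched negative curvature. It sees only the preimages of unit balls and, unlike stability, it is visibly unaffected by quasi-isometries of the target.

Throughout the paper $X$ is a connected, complete, noncompact Riemannian manifold of dimension $m\ge 2$ whose Ricci curvature is bounded below. We scale it so that
$$
\Ric_X\ge -(m-1).
$$
A \emph{pinched Hadamard manifold} is a complete simply connected manifold $Y$ of dimension $k\ge2$, scaled so that its sectional curvatures lie in $[-b^2,-1]$. We write $B(x,r)$ for closed balls, $B^\circ(x,r)$ for open balls, $|A|$ for the volume of $A\subset X$, and $\heat_t(x,z)$ for the heat kernel of $X$.

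A map $f$ is \emph{coarsely $L$-Lipschitz}, $L\ge1$, if $d(f(x),f(z))\le Ld(x,z)+L$. It is an \emph{$L$-quasi-isometric embedding} if also $d(f(x),f(z))\ge d(x,z)/L-L$. A coarsely Lipschitz map is a \emph{coarse embedding} if for each $r$ the preimages of balls of radius $r$ have uniformly bounded diameter. All maps are taken to be Borel, which costs nothing by Lemma \ref{lemma-smooth} below.

\begin{definition}
For a map $f:X\to Y$ we let
$$
\Theta_f(t,r)=\sup_{x\in X,\ y\in Y}\ \int\limits_{f^{-1}(B(y,r))}\heat_t(x,z)\,dz .
$$
We call $f$ \emph{dispersing} if $\Theta_f(t,1)\le C_0e^{-c_0t}$ for some $C_0,c_0>0$ and all $t>0$. We call $X$ dispersing if its identity map is.
\end{definition}

\begin{definition}
A map $f$ from $X$ to a pinched Hadamard manifold is \emph{degenerate} if there exists $D$ such that, for every $R$, some ball of radius $R$ is mapped into the $D$-neighborhood of some geodesic.
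\end{definition}

Our main result is the following.

\begin{theorem}\label{thm-main-1}
Let $Y$ be a pinched Hadamard manifold and let $f:X\to Y$ be coarsely Lipschitz. The following are equivalent:
\begin{enumerate}
\item[(a)] $f$ is nondegenerate and at bounded distance from a harmonic map;
\item[(b)] $f$ is dispersing;
\item[(c)] $\liminf_{t\to\infty}\,t^{4+(k-1)b}\,\Theta_f(t,1)=0$.
\end{enumerate}
When they hold, there is only one harmonic map at bounded distance from $f$.
\end{theorem}

\begin{corollary}\label{cor-compose}
Let $Y,Y'$ be pinched Hadamard manifolds, $h:X\to Y$ a nondegenerate Lipschitz harmonic map, and $g:Y\to Y'$ a coarse embedding. Then $g\circ h$ is at bounded distance from a unique harmonic map.
\end{corollary}

Indeed, the $g$-preimage of a unit ball is covered by a bounded number of unit balls, so (b) passes from $h$ to $g\circ h$. The theorem of Benoist and Hulin on coarse embeddings, and with it the Schoen Conjecture, is the case when $h$ is the identity.

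Next, we determine the domains for which the Schoen Conjecture is true. Let $\lambda_0(X)$ be the bottom of the $L^2$ spectrum of $-\lap$, and call $X$ \emph{noncollapsed} if $\inf_x|B(x,1)|>0$.

\begin{theorem}\label{thm-main-2}
Let $Y$ be a pinched Hadamard manifold.
\begin{enumerate}
\item If $X$ is dispersing, then every coarse embedding $f:X\to Y$ is at bounded distance from a unique harmonic map. The same holds for every coarsely Lipschitz $f$ such that $f^{-1}(B(y,1))\cap B(x,R)$ is covered by $e^{o(R)}$ unit balls, uniformly in $x$ and $y$.
\item If $X$ is not dispersing and has a coarse (respectively quasi-isometric) embedding into $Y$, then it has one that is not at bounded distance from any harmonic map.
\item If $X$ is dispersing then $\lambda_0(X)>0$. The converse holds if $X$ is noncollapsed.
\end{enumerate}
\end{theorem}

In (1) there is no assumption on the topology or the sectional curvature of $X$, and $X$ need not be Gromov hyperbolic.

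Existence comes from the next theorem, which allows singular targets and uses the heat kernel at one time only. If $Y$ is a $\delta$-hyperbolic $\CAT(0)$ space, we let $\kappa=1$ when $Y$ is $\CAT(-1)$, and $\kappa=1+2\delta$ otherwise.

\begin{theorem}\label{thm-main-3}
Let $Y$ be a proper Gromov hyperbolic $\CAT(0)$ space. There exists $C=C(m,\kappa)\ge 1$ with the following property. Suppose that $f:X\to Y$ is coarsely $L$-Lipschitz and that for a single $t\ge CL$ we have
\begin{equation}\label{eq-one-time}
\Theta_f(t,\,\kappa\log t+CL)\le t^{-4}.
\end{equation}
Then there is a Lipschitz harmonic map $h:X\to Y$ with $\sup_X d(f,h)\le CL^8t^{10}$.
\end{theorem}

\begin{corollary}\label{cor-qi}
Let $X$ be dispersing and let $Y$ be a proper Gromov hyperbolic $\CAT(0)$ space.
\begin{enumerate}
\item Every $L$-quasi-isometric embedding $X\to Y$ is within distance $CL^{28}$ of a harmonic map, where $C=C(m,\kappa,C_0,c_0)$.
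\item Suppose that $Y$ is $\CAT(-1)$, that $f:X\to Y$ is coarsely Lipschitz, and that the preimage of every ball of radius $r$ is covered by $\mathcal N(r)$ unit balls. If
$$
\liminf_{r\to\infty}e^{-r}\log\mathcal N(r)=0,
$$
then $f$ is at bounded distance from a harmonic map.
\end{enumerate}
\end{corollary}

A $K$-quasiconformal map of $\Sp^2$ extends to a quasi-isometry of $\Hy^3$ whose constants depend only on $K$. Thus (1) for $X=Y=\Hy^3$, together with uniqueness, contains the two main theorems of \cite{m-1}.

\begin{corollary}\label{cor-gap}
Let $X$ be Gromov hyperbolic and noncollapsed. The following are equivalent:
\begin{enumerate}
\item $\lambda_0(X)>0$;
\item every quasi-isometric embedding of $X$ into a proper Gromov hyperbolic $\CAT(0)$ space is at bounded distance from a harmonic map;
\item every quasi-isometric embedding of $X$ into a real hyperbolic space is at bounded distance from a harmonic map.
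\end{enumerate}
Without the noncollapsing assumption, (2) and (3) are equivalent to $X$ being dispersing.
\end{corollary}

\begin{remark}
The powers of $t$ and $L$ above are not claimed to be optimal. Theorem \ref{thm-main-1} does not decide which degenerate maps are close to harmonic ones, and we say nothing about the higher rank targets of \cite{r-s}.
\end{remark}

\begin{remark}
The letters $C$ and $c$ stand for positive constants that may change from line to line. The parameters on which they depend are listed in parentheses or at the start of the argument.
\end{remark}

\subsection{A horosphere that marks the threshold}
We show that for $\CAT(-1)$ targets the radius in (\ref{eq-one-time}) is optimal up to the additive constant, and that the limit in Corollary \ref{cor-qi} (2) cannot be allowed to be merely finite.

Let $X=\Hy^2$ and let $Y=\R\times\Hy^2$ with the metric $g_Y=ds^2+e^{2s}g_{\Hy^2}$. This is a Hadamard manifold of curvature at most $-1$. Let $f(x)=(0,x)$. The product of $\R$ with a geodesic of $\Hy^2$ is a totally geodesic hyperbolic plane in $Y$, so
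$$
2\sinh\frac{d(f(x),f(z))}{2}=d(x,z).
$$
Hence $f$ is a $1$-Lipschitz coarse embedding, the preimage of a ball of radius $r$ has diameter at most $e^r$, and we can take $\mathcal N(r)\le C\exp(e^r)$. Since $\lambda_0(\Hy^2)=1/4$, estimate (\ref{eq-gap}) below gives
$$
\Theta_f(t,\log t-3)\le C\exp(e^{-3}t-t/4)\le Ce^{-t/5},\qquad t>e^3 .
$$

Suppose that $h$ is harmonic and at bounded distance from $f$. The function $\varphi=e^{s\circ h}$ lies between two positive constants, and $\Hess e^s=e^sg_Y$ gives $\lap\varphi=\varphi|dh|^2$. Choose $x_j$ with $\varphi(x_j)\to\sup\varphi$. For every $R$, the energy of $h$ on $B(x_j,R+2)$ tends to zero by Lemma \ref{lemma-green}, so the diameter of $h(B(x_j,R))$ tends to zero by (\ref{eq-zzz}). This is impossible for large $R$, because $f$ is a coarse embedding.

\subsection{The main ideas}
We solve the Dirichlet problem with boundary values $f$ on large domains, as in \cite{b-h-1}. Following the idea introduced in \cite{m-1}, we then average around a point where the solution is farthest from $f$. The averages are taken along a Markov chain $Z_0,Z_1,\dots$ obtained by sampling Brownian motion. There are three ingredients.

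\begin{itemize}
\item The drift inequality
$$
\Ex_x\,d(f(Z_N),p)\ge d(f(x),p)+1,\qquad x\in X,\ p\in Y,
$$
implies existence. This principle is due to Riestenberg and Smillie \cite{r-s}, and so is its proof by a square root gradient estimate and a four point comparison. We prove the version we need, with a polynomial bound.

\item Condition (\ref{eq-one-time}) implies the drift inequality. This is the main new step. Let $u_j=d(f(Z_j),p)$. If $u_j$ is almost the smallest of the numbers $u_{j-n},\dots,u_j$, then the exponential divergence of geodesics forces $f(Z_j)$ to lie within about $\kappa\log n$ of the geodesic from $f(Z_{j-n})$ to $p$. So $f(Z_j)$ lies in one of $n+1$ balls that were already known at time $j-n$, and this is unlikely. It follows that the minimum of $u$ over a sliding window of length $n$ tends to increase. No boundary map is used.

\item If $h$ is a nondegenerate Lipschitz harmonic map, then the Laplacian of $\log\cosh d(h,y)$ has a definite average over every ball of a fixed radius. This pushes the image of Brownian motion away from $y$ at linear speed, so $h$ is dispersing.
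\end{itemize}

\begin{remark}
Linear progress in hyperbolic spaces is a familiar theme for random walks on groups. Goldsborough and Sisto \cite{g-s} proved it for certain Markov chains that are not invariant, assuming a group action with suitable properties. We have no group at our disposal.
\end{remark}

\subsection{Organization of the paper}
Section 2 collects the estimates on $X$ and the facts about harmonic maps that we use. In Section 3 we introduce the chain $Z_j$ and state the drift theorem. Assuming it, we prove Theorem \ref{thm-main-3} in Section 4, Theorem \ref{thm-main-1} in Section 5, and the remaining results in Section 6. The last section contains the proof of the drift theorem.

\section{Preliminaries}

\subsection{Brownian motion and comparison estimates}
By the Bishop--Gromov inequality, a ball of radius $R$ in $X$ is covered by $C(m)e^{2mR}$ unit balls, and
\begin{equation}\label{eq-bg}
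|B(z,s)|\ge c(m,R,s)\,|B(x,R)|,\qquad z\in B(x,R).
\end{equation}
A ball of radius $r$ in a pinched Hadamard manifold is covered by $C(k,b)e^{(k-1)br}$ unit balls.

Let $W_t$ be the Brownian motion on $X$ with generator $\lap$, and let $\Prob_x$ and $\Ex_x$ refer to $W_0=x$. The Laplacian comparison theorem gives $\lap\cosh d(x,\cdot)\le m\cosh d(x,\cdot)$ in the sense of distributions. Thus $W_t$ is defined for all times and $e^{-mt}\cosh d(x,W_t)$ is a supermartingale (see \cite{hsu} for background). Consequently
\begin{equation}\label{eq-exit}
\Ex_x\cosh d(x,W_t)\le e^{mt},\qquad
\Prob_x\Big(\max_{s\le t}d(x,W_s)\ge R\Big)\le\frac{e^{mt}}{\cosh R}.
\end{equation}
We use two special cases of the Gaussian heat kernel bounds \cite{l-y}, \cite{sc}:
\begin{equation}\label{eq-heat}
\heat_2(x,x)\le\frac{C(m)}{|B(x,1)|},\qquad
\heat_s(x,z)\ge\frac{c(m,R)}{|B(x,1)|},
\end{equation}
where $\frac12\le s\le1$ and $z\in B(x,R)$.

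For $z\in X$ and $S\ge2$ define the barrier
$$
\beta_{z,S}=e^{-3m\,d(z,\cdot)}-e^{-3mS}.
$$
It is subharmonic outside $B(z,\frac12)$, because $\lap d(z,\cdot)\le (m-1)\coth\frac12\le 3m$ there. It is at most $1$, it vanishes where $d(z,\cdot)=S$, and it is at least $c(m,S)$ on $B(z,S-1)$.

The next lemma rests on a standard lower bound for the Green function (compare \cite[Section 2]{r-s}).

\begin{lemma}\label{lemma-green}
Let $R\ge2$ and let $\varphi$ be continuous and subharmonic near $B(x,R+6)$. Then the measure $\lap\varphi$ satisfies
$$
\lap\varphi\big(B(x,R)\big)\le C(m,R)\,|B(x,1)|\,\Big(\max_{B(x,R+6)}\varphi-\varphi(x)\Big).
$$
\end{lemma}

\begin{proof}
Let $G$ be the Green function of $B^\circ(x,R+6)$ with pole $x$. The Riesz decomposition of the nonnegative superharmonic function $\max\varphi-\varphi$ gives $\int G\,d(\lap\varphi)\le\max\varphi-\varphi(x)$. So it suffices to show that $G\ge c/|B(x,1)|$ on $B(x,R)$.

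Take a $1$-Lipschitz function $\eta$ equal to $1$ on $B(x,1)$ and to $0$ outside $B(x,2)$. Since $\int\langle\nabla G,\nabla\eta\rangle=1$, there is a point $z$ with $1\le d(x,z)\le2$ and $|\nabla G(z)|\ge1/|B(x,2)|$. The Cheng--Yau estimate \cite{c-y} gives $|\nabla G|\le C(m)G$ where $\frac12\le d(x,\cdot)\le3$. Hence $G\ge c/|B(x,1)|$ on $B(z,\frac12)$. By the minimum principle, $G\ge c\,\beta_{z,R+3}/|B(x,1)|$ where $\frac12\le d(z,\cdot)\le R+3$. Since $B(x,R)\subset B(z,R+2)$, we are done.
\end{proof}

We also need to pass from integrals over balls to integrals over segments.

\begin{lemma}\label{lemma-segment}
For $R\ge2$ and $M\ge1$ there exists $\epsilon=\epsilon(m,R,M)>0$ with the following property. Let $F:B(x,R)\to[0,M]$ be continuous and let $v:B(x,R)\to\R$ be $M$-Lipschitz. Suppose that $v(z)\le\int_\sigma F\,ds$ for every $z\in B(x,R)$ and every minimizing geodesic $\sigma$ from $x$ to $z$. If $v>1$ at some point of $B(x,R-1)$, then
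$$
\int\limits_{B(x,R)}F^2\ge\epsilon\,|B(x,1)|.
$$
\end{lemma}

\begin{proof}
Let $z_0$ be that point and let $s=1/(4M)$. For $z$ outside the cut locus of $x$, let $I(z)$ be the integral of $F$ over the part of the segment $[x,z]$ outside $B(x,s)$. On $B(z_0,s)$ we have $v\ge\frac34$, and so $I\ge\frac12$. In polar coordinates at $x$, the volume density divided by $\sinh^{m-1}r$ is nonincreasing in $r$. Therefore
$$
\frac12|B(z_0,s)|\le\int\limits_{B(x,R)}I\le R\Big(\frac{\sinh R}{\sinh s}\Big)^{m-1}\int\limits_{B(x,R)}F .
$$
Now apply (\ref{eq-bg}) and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The target}
For $\CAT(0)$ and hyperbolic spaces see \cite{br-h}. The Gromov product is $(y|y')_p=\frac12(d(y,p)+d(y',p)-d(y,y'))$, and $Y$ is $\delta$-hyperbolic if
\begin{equation}\label{eq-hyp}
(y|y'')_p\ge\min\{(y|y')_p,(y'|y'')_p\}-\delta
\end{equation}
for all $p,y,y',y''$. In a geodesic space this implies $d(p,[y,y'])\le(y|y')_p+2\delta$.

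In the rest of this section $Y$ is a complete $\CAT(0)$ space. Nearest point projections to closed convex sets are $1$-Lipschitz, and any four points satisfy Reshetnyak's inequality (see \cite[Proposition 2.4]{sturm})
\begin{equation}\label{eq-four}
d(p,q')^2+d(p',q)^2\le d(p,q)^2+d(p',q')^2+2\,d(p,p')\,d(q,q').
\end{equation}

The following smoothing lemma is well known (see \cite{b-h-2}, \cite{r-s}).

\begin{lemma}\label{lemma-smooth}
A coarsely $L$-Lipschitz map $f:X\to Y$ is within distance $3L$ of a $C(m)L$-Lipschitz map.
\end{lemma}

\begin{proof}
Take a maximal $1$-separated set $\{x_i\}$ and normalize the functions $\max\{0,2-d(x_i,\cdot)\}$ to a partition of unity $\eta_i$. By Bishop--Gromov, $\sum_i|\nabla\eta_i|\le C(m)$. Send $x$ to the barycenter of the measure with mass $\eta_i(x)$ at $f(x_i)$. This measure is supported in the convex set $B(f(x),3L)$, and the barycenter is $1$-Lipschitz for the $L^1$ Wasserstein distance \cite[Theorem 6.3]{sturm}. Both claims follow.
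\end{proof}

\subsection{Harmonic maps}
A map to $Y$ is harmonic if it locally minimizes the energy of Korevaar and Schoen \cite{k-s}. We write $|dh|^2$ for the energy density. If $Y$ is a Hadamard manifold, these are the usual notions and harmonic maps are smooth. We use the following facts.

\begin{enumerate}
\item If $\Omega\subset X$ is a bounded open set with smooth boundary and $f:\overline\Omega\to Y$ is Lipschitz, there is a continuous map $h:\overline\Omega\to Y$ that is harmonic in $\Omega$ and equal to $f$ on $\partial\Omega$ (\cite[Theorem 2.2]{k-s} and \cite{serb}).
\item If $h,h'$ are harmonic and $q\in Y$, then $d(h,q)$ and $d(h,h')^2$ are subharmonic, and $\lap\, d(h,q)^2\ge2|dh|^2$ in the sense of distributions (\cite[Section 2.4]{k-s}, \cite[Lemma 10.2]{e-f}, \cite{serb}).
\item If $h$ is harmonic near $B(z,4)$, then its pointwise Lipschitz constant satisfies
\begin{equation}\label{eq-zzz}
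\sup_{B^\circ(z,1)}(\operatorname{Lip}h)^2\le\frac{C(m)}{|B(z,2)|}\int\limits_{B(z,2)}|dh|^2 .
\end{equation}
This is due to Zhang, Zhong and Zhu (\cite[Theorem 1.4]{z-z-z} and the remark after it).
\end{enumerate}

The next lemma is a local form of the square root gradient estimate of \cite{r-s}.

\begin{lemma}\label{lemma-gradient}
Let $h$ be harmonic near $B(z,8)$, and suppose that $d(h,q)\le M$ on $B(z,8)$. Then for $z'\in B(z,1)$,
$$
d(h(z),h(z'))\le C(m)\sqrt{M\big(M-d(h(z),q)\big)}\;d(z,z').
$$
In particular, a harmonic map at bounded distance from a coarsely Lipschitz map is Lipschitz.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemma-green} with $R=2$ to $\varphi=d(h,q)^2$. Then use $\lap\varphi\ge2|dh|^2$, estimate (\ref{eq-zzz}), and $M^2-\varphi(z)\le2M(M-d(h(z),q))$. For the last statement take $q=h(z)$.
\end{proof}

\section{Dispersion and drift}

\subsection{Sampling the Brownian motion}
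We have
$$
\Theta_f(t,r)=\sup_{x,y}\Prob_x\big(f(W_t)\in B(y,r)\big).
$$
By the Markov property this is nonincreasing in $t$. If $\sup d(f,f')\le D$, then $\Theta_{f'}(t,r)\le\Theta_f(t,r+D)$.

\begin{definition}
Let $\tau_0=0$ and
$$
\tau_{j+1}=\min\Big\{\tau_j+1,\ \inf\{s>\tau_j:\ d(W_s,W_{\tau_j})=1\}\Big\},\qquad Z_j=W_{\tau_j}.
$$
\end{definition}

The sequence $Z_j$ is a time-homogeneous Markov chain with $d(Z_j,Z_{j+1})\le1$. If $\varphi$ is continuous and subharmonic near $B(z,1)$, then $\Ex_z\varphi(Z_1)\ge\varphi(z)$.

\begin{lemma}\label{lemma-sample}
There exists $C_1=C_1(m)\ge 1$ such that for every $t\ge1$ there is an integer $1\le n\le C_1t$ with the following property. For every $\Lambda$-Lipschitz map $f:X\to Y$ and all $x,y,r$,
$$
\Prob_x\big(f(Z_n)\in B(y,r)\big)\le e^{-t}+C_1t\,\Theta_f(t,r+\Lambda).
$$
\end{lemma}

\begin{proof}
Let $s_0=1/(10m)$. By (\ref{eq-exit}), $\Prob_z(\tau_1\le s_0)\le e^{1/10}/\cosh1<3/4$ for every $z$. Hence $\Ex_z\tau_1\ge s_0/4$, and $\Ex_ze^{-\tau_1}\le e^{-\alpha}$ for some $\alpha=\alpha(m)>0$. Take $n=\lceil2t/\alpha\rceil$. The strong Markov property gives
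$$
\Prob_x(\tau_n<t)\le e^t\,\Ex_xe^{-\tau_n}\le e^{t-\alpha n}\le e^{-t}.
$$
Let $A$ be the event that $\tau_n\ge t$ and $f(Z_n)\in B(y,r)$. On $A$ we have $[\tau_n,\tau_{n+1}]\subset[t,n+1]$, and $f(W_s)\in B(y,r+\Lambda)$ for all $s\in[\tau_n,\tau_{n+1}]$. Therefore
$$
\frac{s_0}{4}\Prob_x(A)\le\Ex_x\big[\mathbf 1_A(\tau_{n+1}-\tau_n)\big]
\le\int\limits_{[t,n+1]}\Theta_f(s,r+\Lambda)\,ds\le(n+1)\Theta_f(t,r+\Lambda).
$$
\end{proof}

\subsection{The drift theorem}
The following theorem says that if $f(Z_n)$ is unlikely to lie in any given ball of logarithmic radius, then on average $f(Z_j)$ moves away from every point of $Y$, however distant.

\begin{theorem}\label{thm-drift}
Let $Y$ be a Gromov hyperbolic complete $\CAT(0)$ space and let $f:X\to Y$ be $\Lambda$-Lipschitz, $\Lambda\ge1$. Suppose that for some integer $n\ge1$,
\begin{equation}\label{eq-small}
\Prob_x\big(f(Z_n)\in B(y,\kappa\log n+2\Lambda+2\kappa)\big)\le\frac1{8\Lambda n^2},\qquad x\in X,\ y\in Y.
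\end{equation}
Then there is an integer $1\le N\le6\Lambda n^2$ such that
\begin{equation}\label{eq-drift}
\Ex_x\,d(f(Z_N),p)\ge d(f(x),p)+1,\qquad x\in X,\ p\in Y.
\end{equation}
\end{theorem}

\begin{remark}
The proof is given in Section 7 and is independent of Sections 4, 5 and 6.
\end{remark}

\section{Proof of Theorem \ref{thm-main-3}}

Most of this section is spent on the following quantitative variant of the existence theorem of \cite{r-s}.

\begin{lemma}\label{lemma-exist}
Let $Y$ be a proper $\CAT(0)$ space, and let $f:X\to Y$ be a $\Lambda$-Lipschitz map, $\Lambda\ge1$, that satisfies (\ref{eq-drift}). Then there is a harmonic map $h:X\to Y$ with $\sup_Xd(f,h)\le C(m)\Lambda^3N^5$.
\end{lemma}

In its proof all constants depend only on $m$.

\subsection{The Dirichlet problem on large domains}
Fix $o\in X$. For $i\ge3$ let $E_i=X\setminus B^\circ(o,i)$, which is not empty. Choose an open set $\Omega_i$ with smooth boundary such that
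$$
\{d(\cdot,E_i)\ge2\}\subset\Omega_i\subset\overline{\Omega_i}\subset\{d(\cdot,E_i)>1\}.
$$
Then $\Omega_i$ is bounded and contains $B(o,i-2)$. Moreover, every point outside $\Omega_i$ is within distance $2$ of a point $z'$ such that $B(z',1)\cap\overline{\Omega_i}=\emptyset$.

Let $h_i$ be the harmonic map on $\Omega_i$ with boundary values $f$. We drop the index $i$ for now. Our aim is the estimate
\begin{equation}\label{eq-aim}
\rho:=\max_{\overline\Omega}d(f,h)\le C\Lambda^3N^5.
\end{equation}
Set $a=\Lambda(N+25)$. We may assume that $\rho\ge a$. Let $x\in\Omega$ be a point where the maximum is attained, and put
$$
p=h(x),\qquad q=f(x),\qquad v=d(h,q),\qquad M=\rho+a\le2\rho .
$$
The function $v$ is subharmonic, $v(x)=\rho$, and $v\le M$ on $\overline\Omega\cap B(x,N+25)$.

Start the chain at $x$. Let $\nu$ be the first $j$ such that $j=N$ or $d(Z_j,X\setminus\Omega)\le10$. Up to and including time $\nu$ the chain is in $\Omega\cap B(x,N)$, and $v(Z_{\min(j,\nu)})$ is a submartingale. Thus, for every $j$,
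\begin{equation}\label{eq-sub}
M-v(Z_{\min(j,\nu)})\ge0,\qquad \Ex_x\big[M-v(Z_{\min(j,\nu)})\big]\le a .
\end{equation}

\subsection{Estimating the chance of reaching the boundary}
Let $z\in\Omega\cap B(x,N)$ satisfy $d(z,X\setminus\Omega)\le10$. Choose $z'$ with $d(z,z')\le12$ and $B(z',1)\cap\overline\Omega=\emptyset$. The set $V=\Omega\cap B^\circ(z',13)$ lies in $B(x,N+25)$, so $M-v$ is nonnegative and superharmonic on it. On $\partial\Omega\cap\overline V$ we have $v=d(f,q)\le a$, that is, $M-v\ge\rho$. The minimum principle gives $M-v\ge\rho\,\beta_{z',13}$ on $V$, and so $M-v(z)\ge c\rho$.

When $\nu<N$ this applies to $z=Z_\nu$. From (\ref{eq-sub}) we get
\begin{equation}\label{eq-boundary}
\Prob_x(\nu<N)\le\frac{Ca}{\rho}.
\end{equation}

\subsection{The main inequality}
If $j<\nu$, Lemma \ref{lemma-gradient} applies at $Z_j$. By (\ref{eq-sub}) and the Cauchy--Schwarz inequality,
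\begin{equation}\label{eq-move}
\Ex_x\,d(p,h(Z_\nu))\le C\sum_{j=0}^{N-1}\Ex_x\Big[\mathbf 1_{j<\nu}\sqrt{M(M-v(Z_j))}\Big]\le CN\sqrt{\rho a}.
\end{equation}

We apply (\ref{eq-four}) with $p'=h(Z_\nu)$ and $q'=f(Z_\nu)$. Here $d(p,q)=\rho$, $d(p',q')\le\rho$ and $d(q,q')\le\Lambda N$. Using $s^2\ge\rho^2+2\rho(s-\rho)$ for both terms on the left, we obtain
$$
\big(d(p,f(Z_\nu))-\rho\big)+\big(v(Z_\nu)-\rho\big)\le\frac{\Lambda N}{\rho}\,d(p,h(Z_\nu)).
$$
The second term has nonnegative expectation by (\ref{eq-sub}). By (\ref{eq-drift}), the expectation of the first is at least $1-\Lambda N\,\Prob_x(\nu<N)$. So (\ref{eq-boundary}) and (\ref{eq-move}) yield
$$
1\le C\,\frac{\Lambda Na}{\rho}+C\Lambda N^2\sqrt{\frac a\rho}.
$$
Since $a\le26\Lambda N$, this proves (\ref{eq-aim}).

\subsection{The end of the proof}
By (\ref{eq-aim}) and Lemma \ref{lemma-gradient}, on every compact set the maps $h_i$ are eventually uniformly bounded and uniformly Lipschitz. As $Y$ is proper, a subsequence converges locally uniformly to a locally Lipschitz map $h$ with $\sup d(f,h)\le C\Lambda^3N^5$. Let $U$ be a bounded domain with smooth boundary, and let $h'$ be the harmonic map on $U$ with boundary values $h$. Along the subsequence, the maximum principle gives $\max_{\overline U}d(h',h_i)\le\max_{\partial U}d(h,h_i)\to0$. So $h=h'$ on $U$, and $h$ is harmonic. This proves Lemma \ref{lemma-exist}.

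Now let $f$ and $t$ be as in Theorem \ref{thm-main-3}. Let $f'$ be the map from Lemma \ref{lemma-smooth}, which is $\Lambda$-Lipschitz with $\Lambda=C_2L$ and $C_2=C_2(m)\ge 1$. Let $n\le C_1t$ be given by Lemma \ref{lemma-sample}. If $C=C(m,\kappa)$ is large enough, then
$$
\Theta_{f'}(t,\kappa\log n+3\Lambda+2\kappa)\le\Theta_f(t,\kappa\log t+CL)\le t^{-4}.
$$
So for the map $f'$ the probability in (\ref{eq-small}) is at most $e^{-t}+C_1t^{-3}\le(6+C_1)t^{-3}$. This is at most $1/(8\Lambda n^2)$ provided $t\ge8(6+C_1)C_1^2C_2L$, which holds if $C$ is large enough. Theorem \ref{thm-drift} and Lemma \ref{lemma-exist} now give a harmonic map $h$ with
$$
\sup_Xd(f,h)\le3L+C(m)\Lambda^3(6\Lambda n^2)^5\le CL^8t^{10}.
$$
It is Lipschitz by Lemma \ref{lemma-gradient}. This proves Theorem \ref{thm-main-3}.

\section{Proof of Theorem \ref{thm-main-1}}

In this section $Y$ is a pinched Hadamard manifold. Constants may depend on $X$, $Y$ and the maps under consideration, but not on points or times. Both degeneracy and dispersion are unchanged when a map is moved by a bounded distance. Clearly (b) implies (c).

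\subsection{Existence: (c) implies (a)}
Covering balls in $Y$ by unit balls, we get
$$
\Theta_f(t,\log t+CL)\le C't^{(k-1)b}\,\Theta_f(t,1).
$$
So (c) implies (\ref{eq-one-time}) for some arbitrarily large $t$, and Theorem \ref{thm-main-3} provides the harmonic map.

Suppose that $f$ is degenerate. Given $t\ge1$, let $R=mt+2$ and choose a ball $B(x,R)$ that is mapped into the $D$-neighborhood of a geodesic. Its image has diameter at most $L(2R+1)$, so it is covered by $Ct$ unit balls. By (\ref{eq-exit}), $\Prob_x(W_t\in B(x,R))\ge\frac12$. Thus $\Theta_f(t,1)\ge c/t$ for all $t\ge1$, which contradicts (c).

\subsection{Necessity: (a) implies (b)}
Let $h$ be a harmonic map at bounded distance from $f$. It is $\Lambda$-Lipschitz for some $\Lambda\ge1$. Since it is nondegenerate, we can fix $R\ge2$ such that
\begin{equation}\label{eq-nondeg}
\max_{B(x,R-1)}d(h,\gamma)>1\quad\text{for every $x\in X$ and every geodesic $\gamma\subset Y$.}
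\end{equation}
For $y\in Y$ let $r=d(\cdot,y)$ and $u=\log\cosh d(h,y)$. Hessian comparison gives
\begin{equation}\label{eq-hess}
(g_Y-dr^2)+\frac{dr^2}{\cosh^2r}\le\Hess\log\cosh r\le b\,g_Y .
\end{equation}
Since $h$ is harmonic, $\lap u$ is the trace of the pull-back of this Hessian. So $u$ is smooth, nonnegative and $\Lambda$-Lipschitz, and $0\le\lap u\le mb\Lambda^2$.

\begin{lemma}\label{lemma-mass}
There is $\epsilon>0$ such that $\int_{B(x,R)}\lap u\ge\epsilon|B(x,1)|$ for all $x\in X$ and $y\in Y$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a complete geodesic through $y$ and $h(x)$. By Lemma \ref{lemma-segment} and (\ref{eq-nondeg}), it suffices to prove
\begin{equation}\label{eq-line}
d(h(z),\gamma)\le C\int_\sigma\sqrt{\lap u}\;ds
\end{equation}
for every minimizing geodesic $\sigma$ from $x$ to a point $z\in B(x,R)$.

If $r(h(x))\le\Lambda R+1$, then (\ref{eq-hess}) gives $|dh|^2\le\cosh^2(2\Lambda R+1)\lap u$ on $B(x,R)$, and (\ref{eq-line}) follows.

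Otherwise let $S=r(h(x))+\Lambda R$. The set $h(B(x,R))$ lies in the shell $S-2\Lambda R\le r\le S$, on which $r\ge1$. Let $\pi$ be the radial projection from this shell onto the sphere $r=S$. For a tangent vector $\xi$, let $\xi^\perp$ be its component orthogonal to $\nabla r$. By Rauch comparison,
$$
|d\pi(\xi)|\le\frac{\sinh bS}{\sinh br}|\xi^\perp|\le C|\xi^\perp|.
$$
By (\ref{eq-hess}), the length of $\pi\circ h\circ\sigma$ is therefore at most the right side of (\ref{eq-line}). This curve starts on $\gamma$. Finally, $d(\cdot,\gamma)$ is convex and vanishes at $y$, so $d(h(z),\gamma)\le d(\pi(h(z)),\gamma)$. This proves (\ref{eq-line}).
\end{proof}

Let $T=u(W_1)-u(x)$. By It\^o's formula, Lemma \ref{lemma-mass} and (\ref{eq-heat}),
$$
\Ex_xT=\int_0^1\!\int_X\heat_s(x,z)\lap u(z)\,dz\,ds\ge c_1>0.
$$
By (\ref{eq-exit}), $\Ex_xe^{|T|/\Lambda}\le2e^m$. Hence for $0<\alpha\le1/(2\Lambda)$,
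$$
\Ex_xe^{-\alpha T}\le1-\alpha\Ex_xT+\frac{\alpha^2}2\Ex_x\big[T^2e^{\alpha|T|}\big]\le1-c_1\alpha+C\alpha^2.
$$
Fix $\alpha$ so small that the right side is a number $\theta<1$. It does not depend on $x$ or $y$. The Markov property gives $\Ex_xe^{-\alpha u(W_j)}\le\theta^je^{-\alpha u(x)}\le\theta^j$ for all integers $j\ge0$. Since $u\le1$ on $h^{-1}(B(y,1))$, we conclude that $\Theta_h(j,1)\le e^\alpha\theta^j$. As $\Theta_h$ is monotone in $t$, the map $h$ is dispersing, and so is $f$.

\subsection{Uniqueness}
As in \cite{l-w} and \cite{b-h-2}, we look near points where the distance between two harmonic maps is almost maximal. Lemma \ref{lemma-segment} lets us do so without taking limits of the domain.

Let $h_0=h$ be as above, so that (\ref{eq-nondeg}) holds, and let $h_1$ be another harmonic map at bounded distance from $f$. We may assume that both are $\Lambda$-Lipschitz. Let $w=d(h_0,h_1)$ and suppose that $D=\sup w>0$. Choose $x_j$ with $w(x_j)\to D$.

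The function $D^2-w^2$ is nonnegative, Lipschitz and superharmonic, so
$$
\int_X\heat_1(x_j,z)\big(D^2-w^2(z)\big)\,dz\le D^2-w^2(x_j)\to0.
$$
By (\ref{eq-heat}), (\ref{eq-bg}) and the Lipschitz bound, its maximum over $B(x_j,R)$ tends to zero. We may thus assume that $w\ge D/2$ on $B(x_j,R)$.

For $z$ in this ball let $\gamma_z:\R\to Y$ be the unit speed geodesic with $\gamma_z(0)=h_0(z)$ and $\gamma_z(w(z))=h_1(z)$. Let $Q=|dh_0^\perp|^2+|dh_1^\perp|^2$, where $\perp$ now denotes the component normal to $\gamma_z$. Since the curvature of $Y$ is at most $-1$, the second variation formula gives the inequality of Schoen and Yau \cite{s-y} (see also \cite[Section 2]{m-1})
$$
\lap w^2\ge2w\tanh(w/2)\,Q .
$$
Applying Lemma \ref{lemma-green} to $w^2$, we get
\begin{equation}\label{eq-Q}
\frac1{|B(x_j,1)|}\int\limits_{B(x_j,R)}Q\to0 .
\end{equation}

Let $\sigma:[0,l]\to X$ be a unit speed minimizing geodesic from $x_j$ to a point $z\in B(x_j,R)$. We claim that
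\begin{equation}\label{eq-slide}
d(h_0(z),\gamma_{x_j})\le C\int_\sigma\sqrt Q\;ds .
\end{equation}
Put $\Gamma(s,t)=\gamma_{\sigma(s)}(t)$. Since $|\partial_t\Gamma|=1$, the Jacobi field $\partial_s\Gamma$ has the form $\alpha(s)\partial_t\Gamma+J_s(t)$, where $J_s$ is a normal Jacobi field. We have $|\alpha|\le\Lambda$ and
$$
J_s(0)=dh_0(\sigma')^\perp,\qquad J_s(w)=dh_1(\sigma')^\perp,\qquad w=w(\sigma(s)).
$$
By Rauch comparison, a normal Jacobi field $J$ that vanishes at $t_0$ satisfies
$$
|t-t_0|\,|J'(t_0)|\le|J(t)|\le b^{-1}\sinh(b|t-t_0|)\,|J'(t_0)|.
$$
Write $J_s$ as the sum of a field that vanishes at $0$ and a field that vanishes at $w$. Since $D/2\le w\le D$, we find that $|J_s(t)|\le C\sqrt{Q(\sigma(s))}$ for $|t|\le\Lambda R$. Now let $t(s)=\int_s^l\alpha$, so that $|t(s)|\le\Lambda R$. The curve $s\mapsto\Gamma(s,t(s))$ starts on $\gamma_{x_j}$, ends at $h_0(z)$, and has velocity $J_s(t(s))$. This proves (\ref{eq-slide}).

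By (\ref{eq-nondeg}) and (\ref{eq-slide}), Lemma \ref{lemma-segment} applies to $v=d(h_0,\gamma_{x_j})$ and $F=C\sqrt Q$, with $M$ independent of $j$. Its conclusion contradicts (\ref{eq-Q}). Hence $h_0=h_1$, and Theorem \ref{thm-main-1} is proved.

\section{Proofs of Theorem \ref{thm-main-2} and the corollaries}

\subsection{Dispersing manifolds}
We first prove part (3) of Theorem \ref{thm-main-2}. Let $P_t$ be the heat semigroup, whose norm on $L^2(X)$ is $e^{-\lambda_0t}$. For $t\ge1$, using $\|\heat_1(x,\cdot)\|_2^2=\heat_2(x,x)$ and (\ref{eq-heat}), we get
\begin{equation}\label{eq-gap}
\Prob_x(W_t\in B(z,1))=\big\langle\heat_1(x,\cdot),P_{t-1}\mathbf 1_{B(z,1)}\big\rangle
\le Ce^{-\lambda_0(t-1)}\sqrt{\frac{|B(z,1)|}{|B(x,1)|}} .
\end{equation}
Since $|B(z,1)|\le C(m)$, a noncollapsed $X$ with $\lambda_0>0$ is dispersing. Conversely, if $X$ is dispersing, then $\langle P_t\varphi,\varphi\rangle=O(e^{-c_0t})$ for every continuous compactly supported $\varphi$. The spectral measure of such a $\varphi$ is then supported in $[c_0,\infty)$. These functions are dense in $L^2(X)$, so $\lambda_0\ge c_0$.

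Next we prove part (1). Coarse embeddings satisfy the covering condition in the statement. If $f$ satisfies it, we take $R=(m+1)t$ in (\ref{eq-exit}) and obtain
$$
\Theta_f(t,1)\le2e^{-t}+e^{o(t)}C_0e^{-c_0t}.
$$
So $f$ is dispersing, and Theorem \ref{thm-main-1} applies.

\subsection{Embeddings that are far from all harmonic maps}
We prove part (2). Let $f:X\to Y$ be a coarse (respectively quasi-isometric) embedding. Since $f(B(z,1))\subset B(f(z),2L)$ and $X$ is not dispersing, neither is $f$. We may assume that $f$ is at bounded distance from a harmonic map $h$, as otherwise there is nothing to prove. Then $h$ is an embedding of the same kind, and by Theorem \ref{thm-main-1} it is degenerate, with some constant $D$. We will slide its image along the geodesics that it follows.

Let $R_j=2D+j$, $j\ge 1$. We choose inductively points $y_j=h(x_j)$ and complete geodesics $\gamma_j$ such that the balls $B_j=B(y_j,4R_j)$ are pairwise disjoint and $h(X)\cap B_j$ lies in the $D$-neighborhood of $\gamma_j$. To do this, note that there is $R'$ such that $h^{-1}(B(h(x),4R_j))\subset B(x,R')$ for all $x$. Also, the set of those $x$ for which $B(h(x),4R_j)$ meets one of the earlier balls has diameter at most some $E<\infty$. Take a ball $B(x,R'+E+1)$ that is mapped into the $D$-neighborhood of a geodesic, and a point $x'$ with $d(x,x')=E+1$. One of $x$ and $x'$ can serve as $x_j$.

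Parametrize $\gamma_j$ by arc length, and let $\gamma_j(t_j(y))$ be the point of $\gamma_j$ nearest to $y$, normalized so that $t_j(y_j)=0$. The map
$$
\psi_j(t)=t+\tfrac12\max\{0,R_j-|t|\}
$$
is a $2$-bi-Lipschitz homeomorphism of $\R$. Define $\Phi:h(X)\to Y$ by
$$
\Phi(y)=\begin{cases}\gamma_j(\psi_j(t_j(y))),&\text{if } y\in B^\circ(y_j,R_j)\text{ for some }j,\\ y,&\text{otherwise.}\end{cases}
$$

We check that $\Phi$ is a quasi-isometric embedding. If $y\in h(X)\cap B_j$ and $d(y,y_j)\ge R_j$, then $|t_j(y)|\ge R_j-2D$, so $\psi_j$ moves $t_j(y)$ by at most $D$. Thus on all of $h(X)\cap B_j$ the map $\Phi$ is within $2D$ of $\gamma_j\circ\psi_j\circ t_j$, while the identity is within $D$ of $\gamma_j\circ t_j$. This gives uniform bounds for pairs of points in the same $B_j$. Suppose that $y,y'$ do not lie in the same $B_j$. If $y$ is moved by $\Phi$, then $y\in B^\circ(y_j,R_j)$ for some $j$, and
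$$
d(\Phi(y),y)\le D+R_j/2\le R_j\le d(y,y')/3 .
$$
The same holds for $y'$. Hence $\frac13d(y,y')\le d(\Phi(y),\Phi(y'))\le\frac53d(y,y')$.

So $\Phi\circ h$ is a coarse (respectively quasi-isometric) embedding. Suppose that it is within distance $A$ of a harmonic map $h'$. On the boundary of the bounded open set $U_j=h^{-1}(B^\circ(y_j,R_j))$ we have $\Phi\circ h=h$, and so $d(h,h')\le A$. By the maximum principle the same bound holds at $x_j$. Therefore
$$
R_j/2-D\le d(\Phi(y_j),y_j)\le2A
$$
for all $j$, which is absurd. This completes the proof of Theorem \ref{thm-main-2}.

\subsection{Proof of Corollary \ref{cor-qi}}
Let $C$ be the constant from Theorem \ref{thm-main-3}, and write $r=\kappa\log t+CL$.

If $f$ is an $L$-quasi-isometric embedding, the preimage of a ball of radius $r$ has diameter at most $L(2r+L)$. Hence
$$
\Theta_f(t,r)\le C'\exp\big(2mL(2r+L)-c_0t\big).
$$
Take $t=AL^2$ with $A\ge1$. Then $L\log t\le L^2(2+\log A)$. If $A=A(m,\kappa,C_0,c_0)$ is large, we have $t\ge CL$ and $\Theta_f(t,r)\le C'e^{-c_0t/2}\le t^{-4}$. Theorem \ref{thm-main-3} gives the bound $CA^{10}L^{28}$, which proves (1).

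In (2) we have $\kappa=1$ and $t=e^{r-CL}$. Along a sequence $r\to\infty$ we have $\log\mathcal N(r)=o(t)$, so eventually $\Theta_f(t,r)\le\mathcal N(r)C_0e^{-c_0t}\le t^{-4}$. Again Theorem \ref{thm-main-3} applies.

\subsection{Proof of Corollary \ref{cor-gap}}
By Theorem \ref{thm-main-2} (3), it suffices to prove the last sentence of the corollary. If $X$ is dispersing then (2) holds by Corollary \ref{cor-qi}, and (2) implies (3). Bonk and Schramm \cite{b-s} proved that a geodesic Gromov hyperbolic space in which balls of radius $2$ are covered by a bounded number of unit balls embeds quasi-isometrically into some $\Hy^k$. This applies to $X$. So (3) and Theorem \ref{thm-main-2} (2) imply that $X$ is dispersing.

\section{Producing the drift}

It remains to prove Theorem \ref{thm-drift}.

\subsection{Paths that end near their lowest point}
The following lemma is a form of the exponential divergence of geodesics.

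\begin{lemma}\label{lemma-low}
Let $p,y_0,\dots,y_n\in Y$, $n\ge1$. Suppose that consecutive points $y_i$ are at distance at most $\Lambda$, and that $d(y_i,p)\ge d(y_n,p)-1$ for all $i$. Then
$$
d\big(y_n,[y_0,p]\big)\le\kappa\log n+\Lambda+2\kappa .
$$
\end{lemma}

\begin{proof}
Let $a=d(y_n,p)-1$. Suppose first that $Y$ is $\CAT(-1)$, and let $s=a-\log n-\Lambda/2$. If $s\le0$, then $p$ itself is close enough to $y_n$. Otherwise let $y_i'$ and $y_i''$ be the points of $[p,y_i]$ at distance $a$ and $s$ from $p$. The point $y'_i$ is the projection of $y_i$ to $B(p,a)$, so $d(y_i',y_{i+1}')\le\Lambda$. Comparison with an isosceles triangle in $\Hy^2$ gives
$$
\sinh\frac{d(y_i'',y_{i+1}'')}2\le\frac{\sinh s}{\sinh a}\sinh\frac\Lambda2\le\frac12e^{s-a+\Lambda/2}=\frac1{2n}.
$$
Thus $d(y_0'',y_n'')\le1$, and $d(y_n,y_0'')\le\log n+\Lambda/2+2$.

In the general case, $(y_i|y_{i+1})_p\ge a-\Lambda/2$ for every $i$. Halving the sequence repeatedly and using (\ref{eq-hyp}), we get
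$$
(y_0|y_n)_p\ge a-\Lambda/2-\delta\lceil\log_2n\rceil .
$$
Since $(y_0|p)_{y_n}=d(y_n,p)-(y_0|y_n)_p$, it follows that
$$
d\big(y_n,[y_0,p]\big)\le(y_0|p)_{y_n}+2\delta\le\delta\log_2n+\Lambda/2+1+3\delta .
$$
This implies the claim for $\kappa=1+2\delta$.
\end{proof}

\subsection{Bad times are rare}
Let $f$ and $n$ be as in Theorem \ref{thm-drift}. Fix $x\in X$ and $p\in Y$, start the chain at $x$, and set
$$
y_j=f(Z_j),\qquad u_j=d(y_j,p).
$$
Call a time $j\ge n$ \emph{bad} if $u_i\ge u_j-1$ for all $j-n\le i\le j$, and \emph{good} otherwise.

\begin{lemma}\label{lemma-bad}
For every $j\ge n$, the probability that $j$ is bad is at most $\dfrac{n+1}{8\Lambda n^2}$.
\end{lemma}

\begin{proof}
If $j$ is bad, then by Lemma \ref{lemma-low} the point $y_j$ is within $\kappa\log n+\Lambda+2\kappa$ of its projection to $[y_{j-n},p]$. This projection is within $d(y_j,y_{j-n})\le\Lambda n$ of $y_{j-n}$. For $0\le i\le n$, let $q_i$ be the point of $[y_{j-n},p]$ at distance $\min\{i\Lambda,u_{j-n}\}$ from $y_{j-n}$. Then
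$$
y_j\in\bigcup_{i=0}^nB(q_i,\kappa\log n+2\Lambda+2\kappa).
$$
The points $q_i$ are determined by $Z_{j-n}$. We condition on $Z_{j-n}$ and apply (\ref{eq-small}) to each of the $n+1$ balls.
\end{proof}

\subsection{The proof of Theorem \ref{thm-drift}}
For $j\ge n-1$ consider the sliding minimum
$$
\mu_j=\min\{u_i:\ j-n<i\le j\}.
$$
Let $j\ge n$. If $j$ is good then $u_j>\mu_{j-1}+1$, and in any case $u_j\ge u_{j-1}-\Lambda\ge\mu_{j-1}-\Lambda$. Since $\mu_j\ge\min\{\mu_{j-1},u_j\}$, we have
\begin{equation}\label{eq-step}
\mu_j\ge\mu_{j-1}\ \text{ if $j$ is good},\qquad\mu_j\ge\mu_{j-1}-\Lambda\ \text{ if $j$ is bad}.
\end{equation}

Now let $j\ge n-1$, and let $S_j$ be the number of bad times among $j+1,\dots,j+n$. We claim that
\begin{equation}\label{eq-block}
\mu_{j+n}\ge\mu_j+1-(\Lambda+1)S_j .
\end{equation}
If $S_j\ge1$, this follows from (\ref{eq-step}). If $S_j=0$, then $u_i>\mu_{i-1}+1\ge\mu_j+1$ for every $j<i\le j+n$, and so $\mu_{j+n}\ge\mu_j+1$.

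By Lemma \ref{lemma-bad},
$$
(\Lambda+1)\,\Ex_xS_j\le\frac{(\Lambda+1)\,n\,(n+1)}{8\Lambda n^2}\le\frac12 .
$$
Thus (\ref{eq-block}) gives $\Ex_x\mu_{j+n}\ge\Ex_x\mu_j+\frac12$. Let
$$
l=\lceil2\Lambda n+2\rceil,\qquad N=n-1+l\,n\le6\Lambda n^2 .
$$
Since $u_N\ge\mu_N$ and $\mu_{n-1}\ge u_0-\Lambda n$, we obtain
$$
\Ex_xu_N\ge u_0-\Lambda n+\frac l2\ge u_0+1 .
$$
The integer $N$ depends on neither $x$ nor $p$. This is (\ref{eq-drift}), and the proof is complete.

\begin{thebibliography}{99}

\bibitem{b-h-1} Y. Benoist and D. Hulin, \emph{Harmonic quasi-isometric maps between rank one symmetric spaces}, Ann. of Math. 185 (2017), 895--917.

\bibitem{b-h-2} Y. Benoist and D. Hulin, \emph{Harmonic quasi-isometric maps II: negatively curved manifolds}, J. Eur. Math. Soc. 23 (2021).

\bibitem{b-h-3} Y. Benoist and D. Hulin, \emph{Harmonic quasi-isometric maps III: quotients of Hadamard manifolds}, arXiv:2007.03250.

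\bibitem{b-s} M. Bonk and O. Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. 10 (2000), 266--306.

\bibitem{br-h} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{c-y} S. Y. Cheng and S. T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. 28 (1975).

\bibitem{e-f} J. Eells and B. Fuglede, \emph{Harmonic maps between Riemannian polyhedra}, Cambridge University Press, 2001.

\bibitem{g-s} A. Goldsborough and A. Sisto, \emph{Markov chains on hyperbolic-like groups and quasi-isometries}, arXiv:2111.09837.

\bibitem{hsu} E. P. Hsu, \emph{Stochastic analysis on manifolds}, American Mathematical Society, 2002.

\bibitem{k-s} N. Korevaar and R. Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993), 561--659.

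\bibitem{l-m} M. Lemm and V. Markovic, \emph{Heat flows on hyperbolic spaces}, J. Differential Geom. 108 (2018).

\bibitem{l-w} P. Li and J. Wang, \emph{Harmonic rough isometries into Hadamard space}, Asian J. Math. 2 (1998).

\bibitem{l-y} P. Li and S. T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).

\bibitem{m-1} V. Markovic, \emph{Harmonic maps between 3-dimensional hyperbolic spaces}, Invent. Math. 199 (2015).

\bibitem{m-2} V. Markovic, \emph{Harmonic maps and the Schoen conjecture}, J. Amer. Math. Soc. 30 (2017).

\bibitem{p-s} P. Pankka and J. Souto, \emph{Harmonic extensions of quasiregular maps}, preprint, 2017.

\bibitem{r-s} J. M. Riestenberg and P. Smillie, \emph{Harmonic maps to Hadamard spaces and a universal higher Teichm\"uller space}, arXiv:2511.11469.

\bibitem{sc} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. 36 (1992).

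\bibitem{s-y} R. Schoen and S. T. Yau, \emph{Compact group actions and the topology of manifolds with nonpositive curvature}, Topology 18 (1979).

\bibitem{serb} T. Serbinowski, \emph{Boundary regularity of harmonic maps to nonpositively curved metric spaces}, Comm. Anal. Geom. 2 (1994).

\bibitem{s-w} H. Sidler and S. Wenger, \emph{Harmonic quasi-isometric maps into Gromov hyperbolic $\CAT(0)$-spaces}, J. Differential Geom. 118 (2021); arXiv:1804.06286.

\bibitem{sturm} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003).

\bibitem{tosic} O. To\v{s}i\'c, \emph{Harmonic projections in negative curvature II: large convex sets}, arXiv:2310.05796.

\bibitem{z-z-z} H.-C. Zhang, X. Zhong and X.-P. Zhu, \emph{Quantitative gradient estimates for harmonic maps into singular spaces}, Sci. China Math. 62 (2019); arXiv:1711.05245.

\end{thebibliography}

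\end{document}
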